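\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{float}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}

\title{A proof of the F\"{u}redi-Kahn-Seymour conjecture on hypergraph matching}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
F\"{u}redi, Kahn and Seymour conjectured in 1993 that every hypergraph with edge weights $w(e) \geq 0$ contains a matching $M$ for which $\sum_{e \in M} (|e|-1+1/|e|)\, w(e)$ is at least the maximum weight of a fractional matching. We prove this conjecture, with a polynomial-time algorithm and with an additional gain from vertices that the fractional matching leaves unsaturated. The best previous coefficient for general hypergraphs, due to Bansal and Harris, was $|e| - \Theta(1/|e|)$. Our algorithm is guided by a quadratic potential and does not use basic LP solutions. We also show that the iterated rounding algorithm of Bansal and Harris can get stuck at the conjectured coefficients, which disproves a conjecture of theirs.
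\end{abstract}

\section{Introduction}
Throughout, $H = (V,E)$ is a finite hypergraph whose edges are non-empty subsets of $V$. A \emph{$k$-edge} is an edge with $k$ vertices, and the maximum edge size is the \emph{rank}. We write $N(v)$ for the set of edges through a vertex $v$, and $N[e] = \bigcup_{v \in e} N(v)$ for the set of edges meeting an edge $e$, including $e$ itself. For a function $y$ on the edges, a vertex $v$ and a set $S \subseteq E$, we put
\[
y(S) = \sum_{e \in S} y(e), \qquad y(v) = y(N(v)).
\]
A \emph{matching} is a set of edges no two of which meet. A \emph{fractional matching} is a function $x: E \rightarrow \mathbb R_{\geq 0}$ with $x(v) \leq 1$ for every vertex $v$, and the extreme points of the resulting polytope are called \emph{basic}. Given weights $w: E \rightarrow \mathbb R_{\geq 0}$, we write $w(x) = \sum_e w(e) x(e)$.

\paragraph{The FKS Conjecture.} F\"{u}redi, Kahn \& Seymour \cite{fks} proposed a bound on the integrality gap of hypergraph matching in which each edge is charged according to its own size. Define
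\[
\gamma(e) = |e| - 1 + 1/|e|.
\]
The two forms below are equivalent by LP duality.

\begin{conjecture}[FKS conjecture \cite{fks}]
\label{fks-conj}
The following hold for every fractional matching $x$ of $H$.

(Primal) For all weights $w \geq 0$, some matching $M$ has $\sum_{e \in M} \gamma(e) w(e) \geq w(x)$.

(Dual) Some random matching $M$ has $\Pr(e \in M) \geq x(e)/\gamma(e)$ for all edges $e$.
\end{conjecture}

Projective planes show that the coefficient of $k$-edges cannot be lowered when $k-1$ is a prime power. Three cases were settled in \cite{fks}: uniform hypergraphs, intersecting hypergraphs, and constant weights. Chan \& Lau \cite{chan} made the uniform case algorithmic. For general hypergraphs, Brubach, Sankararaman, Srinivasan \& Xu \cite{brubach} obtained the coefficient $|e| + O(|e| \exp(-|e|))$, and conjectured that a random matching as in the dual form can be sampled efficiently. Anegg, Angelidakis \& Zenklusen \cite{anegg} lowered the coefficient to $|e| - (|e|-1)x(e)$, which approaches $|e|$ when $x(e)$ is small. To our knowledge, the best bounds in terms of edge sizes are those of Bansal \& Harris.

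\begin{theorem}[\cite{bh}]
\label{bh-thm}
Conjecture~\ref{fks-conj} is true in rank $3$. In every rank, it is true if the coefficient of $k$-edges, for $k \geq 2$, is raised to $1/h_\infty(k) = k - \Theta(1/k)$, where
\[
h_\infty(k) = \sum_{i \geq 1} \frac{(-1)^{i+1} (k-2)!}{(k-2+i)!}.
\]
\end{theorem}

The algorithms of \cite{chan,bh} repeatedly compute a basic optimal solution and look for an edge whose neighborhood carries little of it. Bansal \& Harris showed that this approach would prove the FKS conjecture, given the following statement.

\begin{conjecture}[{\cite[Conjecture 2.4]{bh}}]
\label{bh-conj}
If $E \neq \emptyset$ and $x$ is a basic fractional matching, then some edge $e$ has $\sum_{f \in N[e]} x(f)/\gamma(f) \leq 1$.
\end{conjecture}

A related line of work compares an algorithm with the best \emph{integral} matching in a hypergraph of rank $k$. There the ratio $k/4 + o(k)$ was recently reached for arbitrary weights \cite{settling}; see also \cite{almost}. Guarantees of that kind do not bound the integrality gap in Conjecture~\ref{fks-conj}.

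\section{Rounding with a quadratic potential and our results}
We remove edges one neighborhood at a time, and measure what is left by a quadratic potential. Paying for a chosen element with the drop in a potential is a familiar way to find independent sets; see Shearer \cite{shearer}, and \cite{almost} for a recent use in set packing. Our potential is related to the Motzkin--Straus quadratic form \cite{ms} and its weighted version \cite{ghpr}, with intersection sizes in place of adjacencies. One of our two moves is a local-ratio step \cite{BY04}, as in \cite{chan,bh}.

Singleton edges are easy to remove, and we postpone them to the end of Section~\ref{keysec}. Define
\[
\beta(e) = \frac{\gamma(e)}{|e|} = 1 - \frac{|e|-1}{|e|^2}.
\]
Note that $\beta(e) \geq 3/4$, with equality for $2$-edges.

\begin{definition}
A \emph{state} $(H,t,u)$ consists of a hypergraph $H$ without singleton edges and functions $t: E \rightarrow \mathbb R_{>0}$ and $u: E \rightarrow \mathbb R_{\geq 0}$ such that
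\begin{equation}
\label{eq:cap}
\sum_{e \in N(v)} \frac{|e|\, u(e)}{t(e)} \leq 1 \qquad \text{for all } v \in V.
\end{equation}
The \emph{value} of an edge $e$ is $\beta(e) t(e)^2$, and the \emph{potential} of the state is
\[
\Psi = 2 \sum_{e \in E} t(e) u(e) - \sum_{v \in V} u(v)^2.
\]
\end{definition}

We will start from $t(e) = \sqrt{|e| w(e)}$ and $u(e) = x(e) t(e)/|e|$. Then \eqref{eq:cap} says that $x$ is a fractional matching, and the value of $e$ is $\gamma(e) w(e)$.

\begin{definition}
There are two kinds of \emph{moves} at an edge $f$.
\begin{itemize}
\item \emph{Taking $f$} deletes all edges of $N[f]$. Its \emph{reward} is $\beta(f) t(f)^2$.
\item \emph{Shifting $f$ to a vertex $v \in f$} deletes all edges of $N[f] \setminus N(v)$. For each $e \in N(v)$, it replaces $t(e)$ and $u(e)$ by
\[
t'(e) = \sqrt{\max\{t(e)^2 - t(f)^2, 0\}}, \qquad u'(e) = \lambda(e) u(e),
\]
where $\lambda(e) \in [0, t'(e)/t(e)]$ may be chosen freely. The edges with $t'(e) = 0$, which include $f$, are then deleted. Its \emph{reward} is $\frac34 t(f)^2$.
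\end{itemize}
The \emph{cost} of a move is the old potential minus the new one. A move is \emph{affordable} if its cost is at most its reward.
\end{definition}

Neither move increases any ratio $u(e)/t(e)$, so the result is again a state. This leads to the following algorithm.

\medskip
\begin{algorithm}[H]
\caption{$\textsc{Round}(H,t,u)$}
\textbf{if} $E = \emptyset$ \textbf{then} return $\emptyset$ \\
Make an affordable move at some edge $f$, giving a state $(H',t',u')$ \\
$M' \leftarrow \textsc{Round}(H',t',u')$ \\
\textbf{if} $M' \cap N[f] = \emptyset$ \textbf{then} return $M' \cup \{f\}$ \textbf{else} return $M'$
\end{algorithm}

\begin{proposition}
\label{round-prop}
If line 2 always finds a move, then \textsc{Round} makes at most $|E|$ moves and returns a matching of total value at least $\Psi$. If each cost is allowed to exceed the reward by $\zeta \geq 0$, the total value is at least $\Psi - |E| \zeta$.
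\end{proposition}
\begin{proof}
A move at $f$ deletes $f$, which bounds the number of moves, and line 4 preserves the property of being a matching. We claim that the value of the returned matching in the old state is at least the value of $M'$ in the new state, plus the reward.

No edge gains value in a move. If $f$ is added, it contributes $\beta(f) t(f)^2$, which is at least the reward of either move. Otherwise the move was a shift to some vertex $v$, and $M'$ contains an edge $e \in N(v)$. The shift lowered the value of this edge by $\beta(e) t(f)^2 \geq \frac34 t(f)^2$. This proves the claim.

Hence the final matching has value at least the sum of all rewards. The costs sum to $\Psi$, since a state with no edges has potential zero.
\end{proof}

\subsection{Our results}
Our main technical result is that the algorithm can always continue.

\begin{theorem}
\label{key-thm}
Every state with at least one edge has an affordable move.
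\end{theorem}

This gives the FKS conjecture in a stronger form. For a fractional matching $x$, define the \emph{slack} of an edge by
\[
s(e) = \frac{1}{|e|} \sum_{v \in e} \bigl(1 - x(v)\bigr) \in [0,1].
\]

\begin{theorem}
\label{main-thm}
For every hypergraph $H$, fractional matching $x$ and weight function $w \geq 0$, there is a matching $M$ with
\begin{equation}
\label{eq:main}
\sum_{e \in M} \bigl(|e| - 1 + 1/|e|\bigr) w(e) \geq \sum_{e \in E} \bigl(1 + s(e)\bigr) w(e) x(e).
\end{equation}
In particular, Conjecture~\ref{fks-conj} is true.
\end{theorem}

Both theorems are proved in Section~\ref{keysec}, using an inequality for set systems from Section~\ref{lightsec}. In Appendix~\ref{app} we derive the algorithmic and dual versions, which also confirm the sampling conjecture of \cite{brubach}.

\begin{corollary}
\label{main-cor}
Let $x$ be a fractional matching of a hypergraph $H$.
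\begin{enumerate}
\item For rational $x$ and $w$, a matching satisfying \eqref{eq:main} can be found in deterministic polynomial time.
\item Some random matching $M$ has $\Pr(e \in M) \geq (1+s(e))\, x(e)/\gamma(e)$ for all edges $e$. For rational $x$, its distribution can be computed in polynomial time.
\end{enumerate}
\end{corollary}

Finally, Section~\ref{cexsec} shows why we depart from the algorithm of \cite{bh}.

\begin{theorem}
\label{cex-thm}
Conjecture~\ref{bh-conj} is false.
\end{theorem}

Figure~\ref{tab} compares our coefficient with the earlier ones for unrestricted rank.

\begin{figure}[H]
\begin{center}
\begin{tabular}{|c||c|c|c|}
\hline
$k$ & \cite{anegg} & \cite{bh} & Theorem~\ref{main-thm} \\
\hline\hline
2 & 2 & 1.582 & 1.500 \\ \hline
3 & 3 & 2.718 & 2.333 \\ \hline
4 & 4 & 3.784 & 3.250 \\ \hline
5 & 5 & 4.824 & 4.200 \\ \hline
10 & 10 & 9.908 & 9.100 \\ \hline
\end{tabular}
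\caption{\label{tab}The worst-case coefficient of a $k$-edge, to three decimals. Smaller is better.}
\end{center}
\end{figure}

The slack term is also best possible. In a projective plane with lines of size $k$, take $w = 1$ and $x = \theta/k$. Replacing $1 + s(e)$ by $1 + c\, s(e)$ in \eqref{eq:main} would require $\theta(1 + c(1-\theta)) \leq 1$, and for $c > 1$ this fails whenever $1/c < \theta < 1$.

\paragraph{Intuition.} Choose the edge $f$ that maximizes $t(f) - u(N[f])$, and scale so that $t(f) = 1$. We will see that taking $f$ costs at most
\[
1 - \bigl(1 - u(N[f])\bigr)^2 - \sum_{e,g \in N[f]} u(e) u(g) \, \bigl| |e \cap g| - 1 \bigr|.
\]
The leading $1$ corresponds to the coefficient $|f|$. We save on it whenever two edges of $N[f]$ are disjoint, and also whenever they share more than one vertex. If $|f| = k$, we need a total saving of $(k-1)/k^2$. A projective plane with $u = 1/k^2$ saves exactly this much. In Section~\ref{lightsec} we show that no configuration saves less, whatever the sizes of the other edges, provided that $u(v) \leq 1/2$ for all $v \in f$.

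\paragraph{Heavy vertices.} The proviso is needed, since a large sunflower with a one-vertex kernel can save almost nothing. Call a vertex $v \in f$ \emph{heavy for $f$} if $u(v) > t(f)/2$. At such a vertex, \eqref{eq:cap} forces part of the mass $u(v)$ onto edges with $t(e) > t(f)$. These edges survive a shift of $f$ to $v$, and so we keep some of their potential. This is enough unless they are $2$-edges with $t(e)$ only slightly above $t(f)$. For those, we also use the assumption that taking $e$ is not affordable.

\subsection{Simple bounds for the cost of a move}
Fix a state with $E \neq \emptyset$. We define the \emph{score} of an edge, the maximum score, and the \emph{gap} of an edge by
\[
m(e) = t(e) - u(N[e]), \qquad m = \max_{e \in E} m(e), \qquad \sigma(e) = m - m(e) \geq 0.
\]
Scores may be negative. For a set $S$ of edges and a function $y \geq 0$ on $S$, let
\[
D_S(y) = \sum_{e,g \in S} y(e) y(g) \, \bigl| |e \cap g| - 1 \bigr|.
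\]
All such double sums run over ordered pairs and include $e = g$. A function on $S$ is taken to be zero outside $S$.

\begin{proposition}
\label{take-prop}
Let $f$ be any edge, and put $S = N[f]$ and $U = u(S)$. For $e \in S$, let $r(e) = \sum_{g \notin S} |e \cap g|\, u(g)$. Then
\begin{equation}
\label{eq:tr}
t(e) - r(e) \leq m - \sigma(e) + u(N[e] \cap S) \qquad \text{for all } e \in S,
\end{equation}
and taking $f$ costs at most $2mU + U^2 - D_S(u)$.
\end{proposition}
\begin{proof}
Inequality \eqref{eq:tr} follows from $t(e) = m - \sigma(e) + u(N[e])$ and $r(e) \geq u(N[e] \setminus S)$. Since $\sum_v u(v)^2 = \sum_{e,g \in E} |e \cap g|\, u(e) u(g)$, the cost of taking $f$ equals
\begin{equation}
\label{eq:take}
2 \sum_{e \in S} u(e) \bigl(t(e) - r(e)\bigr) - \sum_{e,g \in S} |e \cap g|\, u(e) u(g).
\end{equation}
By \eqref{eq:tr}, this is at most
\[
2mU + \sum_{e,g \in S} u(e) u(g) \bigl( 2 \cdot \mathbf 1[e \cap g \neq \emptyset] - |e \cap g| \bigr).
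\]
The last factor equals $1 - \bigl| |e \cap g| - 1 \bigr|$, whether or not $e$ and $g$ meet.
\end{proof}

Our lower bounds on $D_S$ all come from the identity
\begin{equation}
\label{eq:id}
\sum_{e,g \in S} y(e) y(g) \bigl( |e \cap g| - 1 \bigr) = \sum_{z \in V} y(z)^2 - y(S)^2,
\end{equation}
which holds for every real function $y$ on $S$.

\begin{proposition}
\label{split-prop}
Let $y \geq 0$ be a function on $S$, let $v$ be a vertex, and put $p = y(v)$ and $\rho = y(S) - p$. For $z \neq v$, let $A(z) = y(N(z) \cap N(v))$ and $B(z) = y(N(z) \setminus N(v))$. Then
\[
D_S(y) \geq p^2 - (p - \rho)^2 + \sum_{z \neq v} \bigl(A(z) - B(z)\bigr)^2.
\]
\end{proposition}
\begin{proof}
Apply \eqref{eq:id} to the function that equals $y$ on $N(v)$ and $-y$ elsewhere. The left side is at most $D_S(y)$, and the right side is the stated bound.
\end{proof}

\section{Bounds for edges with no heavy vertex}
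\label{lightsec}
The quantity $k - 1 + 1/k$ enters the proof through the next lemma. Only the size of $f$ appears in it.

\begin{lemma}
\label{core-lem}
Let $f$ be a $k$-edge with $k \geq 2$, and let $S = N[f]$. If $y: S \rightarrow \mathbb R_{\geq 0}$ has $y(v) \leq 1/2$ for all $v \in f$, then
\[
F(y) := \bigl(1 - y(S)\bigr)^2 + D_S(y) \geq \frac{k-1}{k^2}.
\]
\end{lemma}
\begin{proof}
Every edge of $S$ meets $f$, so the admissible functions form a compact set. We may therefore assume that $y$ minimizes $F$ over this set. Let $\mu = 1 - y(S)$.

Suppose first that $y(v) = 1/2$ for some $v \in f$. In Proposition~\ref{split-prop} we then have $p - \rho = \mu$, so $D_S(y) \geq 1/4 - \mu^2$. Thus $F(y) \geq 1/4 \geq (k-1)/k^2$.

Now suppose that $y(v) < 1/2$ for all $v \in f$. The partial derivative of $F$ with respect to $y(e)$ is $2(d(e) - \mu)$, where
\[
d(e) = \sum_{g \in S} y(g) \, \bigl| |e \cap g| - 1 \bigr|.
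\]
By minimality, $d(e) \geq \mu$ for all $e \in S$, with equality whenever $y(e) > 0$. It follows that
\[
F(y) = \mu^2 + \mu\, y(S) = \mu.
\]
As $f \in S$, we also have $\mu \leq d(f) = \sum_{v \in f} y(v) - y(S)$, that is, $\sum_{v \in f} y(v) \geq 1$. So we can fix a vertex $v \in f$ for which $p = y(v)$ lies in $[1/k, 1/2)$.

Define $\phi(e) = \mathbf 1[v \in e] - p$, and apply \eqref{eq:id} to the function $y\phi$. Keeping only the vertex $z = v$ and using $|\phi(e) \phi(g)| \leq (\phi(e)^2 + \phi(g)^2)/2$, we get
\[
\Bigl( \sum_{e \in N(v)} y(e) \phi(e) \Bigr)^2 - \Bigl( \sum_{e \in S} y(e) \phi(e) \Bigr)^2 \leq \sum_{e \in S} y(e) \phi(e)^2 d(e) = \mu \sum_{e \in S} y(e) \phi(e)^2.
\]
The two sums on the left are $p(1-p)$ and $p\mu$. The sum on the right is
\[
p(1-p)^2 + (1 - \mu - p)p^2 = p(1-p) - \mu p^2.
\]
The terms $p^2 \mu^2$ cancel, leaving $p^2(1-p)^2 \leq \mu\, p(1-p)$. Therefore
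\[
F(y) = \mu \geq p(1-p) \geq \frac1k \Bigl(1 - \frac1k\Bigr). \qedhere
\]
\end{proof}

\begin{proposition}
\label{light-prop}
If $f$ has maximum score and no vertex is heavy for $f$, then taking $f$ is affordable.
\end{proposition}
\begin{proof}
Multiplying $t$ and $u$ by the same positive constant preserves \eqref{eq:cap} and scales all costs and rewards equally. So assume $t(f) = 1$. With $S = N[f]$ and $U = u(S)$, we have $m = 1 - U$. By Proposition~\ref{take-prop}, the cost is at most $1 - (1-U)^2 - D_S(u)$. Lemma~\ref{core-lem}, applied to the restriction of $u$ to $S$, shows that this is at most $\beta(f)$.
\end{proof}

\section{Proof of Theorems~\ref{key-thm} and \ref{main-thm}}
\label{keysec}
Consider a state with $E \neq \emptyset$ in which no edge can be taken affordably. We will exhibit an affordable shift.

Let $f$ have maximum score, and scale so that $t(f) = 1$. By Proposition~\ref{light-prop}, some vertex $v \in f$ is heavy for $f$. Split $S = N[f]$ into $C = N(v)$ and $L = S \setminus C$, and write
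\[
p = u(C) = \tfrac12 + \eps, \qquad R = u(L), \qquad \Lambda = 1 - \eps - 4R, \qquad \Delta = \eps \Lambda.
\]
Here $\eps > 0$ and $m = 1 - p - R$. Expanding gives
\begin{equation}
\label{eq:base}
2m(p + R) + p^2 + 2R^2 = 2p - p^2 + 2R(1 - 2p) = \tfrac34 + \Delta.
\end{equation}
By Propositions~\ref{take-prop} and \ref{split-prop}, this quantity is an upper bound on the cost of taking $f$. That cost exceeds $\beta(f) \geq 3/4$, and so $\Delta > 0$. In particular,
\[
\Lambda > 0, \qquad \eps < 1, \qquad R < 1/4.
\]

We shift $f$ to $v$, for a reward of $3/4$. We first bound the cost from above by $3/4 + \Delta$ minus a saving for each edge of $C$. We then bound these savings from below, and show that they add up to at least $\Delta$.

\paragraph{Upper bound on the cost.} For $z \neq v$, let $A(z) = u(C \cap N(z))$ and $B(z) = u(L \cap N(z))$. For $e \in C$, recall that $t'(e) = \sqrt{\max\{t(e)^2 - 1, 0\}}$, and define
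\[
\delta(e) = 1 - t(e) + t'(e), \qquad a(e) = \sum_{z \in e \setminus \{v\}} A(z),
\]
\[
\Gamma_e(\lambda) = 2\lambda \bigl(\delta(e) - R\bigr) - p \lambda^2 + 2\lambda(1-\lambda)\, a(e) + 2(1-\lambda)\, \sigma(e).
\]

\begin{proposition}
\label{shift-prop}
The shift with multipliers $\lambda(e)$ costs at most $\frac34 + \Delta - \sum_{e \in C} u(e) \Gamma_e(\lambda(e))$.
\end{proposition}
\begin{proof}
Let $u'(e) = \lambda(e) u(e)$ for $e \in C$, and put $c = u'(C)$ and $A'(z) = u'(C \cap N(z))$. Before the shift, the terms of the potential that involve $S$ add up to \eqref{eq:take}, which is
\[
2 \sum_{e \in S} u(e) \bigl(t(e) - r(e)\bigr) - p^2 - \sum_{z \neq v} \bigl(A(z) + B(z)\bigr)^2.
\]
Afterwards they add up to $2 \sum_{e \in C} u'(e) (t'(e) - r(e)) - c^2 - \sum_{z \neq v} A'(z)^2$. Suppressing arguments, the cost is thus
\[
2 \sum_{C} (u - u')(t - r) + 2 \sum_{L} u\,(t - r) + 2 \sum_{C} u'\,(t - t') - p^2 + c^2 - \sum_{z \neq v} \bigl( (A+B)^2 - A'^2 \bigr).
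\]
From \eqref{eq:tr} we obtain
\[
t(e) - r(e) \leq
\begin{cases}
m - \sigma(e) + p + \sum_{z \in e \setminus \{v\}} B(z) & \text{if } e \in C, \\
m + R + \sum_{z \in e} A(z) & \text{if } e \in L.
\end{cases}
\]
As $u' \leq u$, we may substitute these bounds. Using \eqref{eq:base} and $m + p = 1 - R$, we find that the cost is at most
\[
\tfrac34 + \Delta - 2 \sum_C u'\,(\delta - R) - 2 \sum_C (u - u')\sigma + c^2 - \sum_{z \neq v} \bigl( (A-B)^2 + 2A'B - A'^2 \bigr).
\]
The summand for $z$ equals $(A - B - A')^2 + 2A'(A - A')$, and so is at least $2A'(A - A')$. By Cauchy--Schwarz,
\[
c^2 \leq p \sum_{e \in C} u(e) \lambda(e)^2, \qquad A'(z)^2 \leq A(z) \sum_{e \in C \cap N(z)} u(e) \lambda(e)^2.
\]
The second inequality gives $\sum_{z \neq v} A'(A - A') \geq \sum_{e \in C} u(e) \lambda(e)(1 - \lambda(e))\, a(e)$. Together with the first, this yields the claim.
\end{proof}

\paragraph{Lower bound on the savings.} We begin with what can be learned from a $2$-edge that is too expensive to take.

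\begin{proposition}
\label{two-prop}
Let $e = \{v,z\}$ be a $2$-edge of $C$, and put $\eta = t(e) - 1$ and $\rho = u(N[e] \setminus C)$. Then $\rho = R + \sigma(e) + \eta$, and
\[
\Delta > \tfrac34 \bigl(t(e)^2 - 1\bigr) + \bigl(\rho - a(e)\bigr)^2 - \bigl(\sigma(e) + \eta\bigr)(1 + 2\rho - 2\eps).
\]
\end{proposition}
\begin{proof}
The first claim holds because $\sigma(e) = (1 - p - R) - (t(e) - p - \rho)$.

Among the edges through $z$, those containing $v$ have mass $a(e)$, and the others have mass $\rho$. So Proposition~\ref{split-prop}, applied to the restriction of $u$ to $N[e]$, gives
\[
D_{N[e]}(u) \geq p^2 - (p - \rho)^2 + (\rho - a(e))^2.
\]
Since taking $e$ is not affordable, Proposition~\ref{take-prop} and \eqref{eq:base} now give
\begin{align*}
\tfrac34 t(e)^2 &< 2m(p + \rho) + p^2 + 2\rho^2 - (\rho - a(e))^2 \\
&= \tfrac34 + \Delta + 2(\rho - R)(m + R + \rho) - (\rho - a(e))^2.
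\end{align*}
It remains to substitute $\rho - R = \sigma(e) + \eta$ and $m + R = 1/2 - \eps$.
\end{proof}

For $e \in C$, let $\Gamma^*_e$ be the maximum of $\Gamma_e(\lambda)$ over $\lambda \in [0, t'(e)/t(e)]$. Note that
\begin{equation}
\label{eq:zero}
\Gamma^*_e \geq \Gamma_e(0) = 2\sigma(e) \geq 0.
\end{equation}

\begin{lemma}
\label{save-lem}
Every edge $e \in C$ satisfies
\begin{equation}
\label{eq:save}
\Gamma^*_e \geq \frac32 \Lambda - \frac{|e|}{2 t(e)} \Bigl( \frac32 \Lambda + \Delta \Bigr).
\end{equation}
\end{lemma}
\begin{proof}
We write $t, t', \delta, a, \sigma$ for the values at $e$, and distinguish three cases.

\medskip\noindent
\emph{Case 1: $t \leq |e|/2$.} The right side of \eqref{eq:save} is negative, so \eqref{eq:zero} suffices.

\medskip\noindent
\emph{Case 2: $t \geq 13/12$.} Then $t' \geq 5/12$. Let $\theta = t - t' = 1/(t + t')$, so that $0 < \theta \leq 2/3$ and $\delta = 1 - \theta \geq 1/3$. We have
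\[
\frac{t'}{t} = \frac{1 - \theta^2}{1 + \theta^2} \geq \delta, \qquad 1 - \frac1t = \frac{(1-\theta)^2}{1 + \theta^2} \leq \delta^2.
\]
Thus $\lambda = \delta$ is allowed, and
\[
\Gamma^*_e \geq (2 - p)\delta^2 - 2R\delta \geq \bigl(\tfrac32 - \eps - 6R\bigr)\delta^2 \geq \tfrac32 \Lambda \delta^2 \geq \tfrac32 \Lambda (1 - 1/t).
\]
This implies \eqref{eq:save}, since $|e| \geq 2$ and $\Delta > 0$.

\medskip\noindent
\emph{Case 3: $|e|/2 < t < 13/12$.} Now $e$ is a $2$-edge, and $t = 1 + \eta$ with $0 < \eta < 1/12$. Inequality \eqref{eq:save} is equivalent to $t\, \Gamma^*_e + \Delta \geq \frac32 \Lambda \eta$. As $\Gamma^*_e \geq 0$, it is enough to prove
\begin{equation}
\label{eq:goal}
\Gamma^*_e + \Delta \geq \tfrac32 \Lambda \eta.
\end{equation}
If $\sigma \geq \Lambda/16$, this follows from \eqref{eq:zero}. Otherwise, the quantity $\rho$ of Proposition~\ref{two-prop} satisfies
\[
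\rho = R + \sigma + \eta \leq R + \frac{1 - 4R}{16} + \frac{1}{12} \leq \frac13.
\]
Let $a_0 = \min\{a, \rho\}$ and $b = \rho - a_0$, so that $b^2 \leq (\rho - a)^2$. Since $\delta = t' - \eta$, we have $\delta - R - \sigma + a_0 = t' - b$. For $\lambda \in [0,1]$, replacing $a$ by $a_0$ can only lower $\Gamma_e(\lambda)$, and so
\[
\Gamma_e(\lambda) \geq 2\lambda(t' - b) - (p + 2a_0)\lambda^2 + 2\sigma \geq 2\lambda(t' - b) - (p + 2\rho)\lambda^2 + 2\sigma.
\]
We add the bound of Proposition~\ref{two-prop}, using $t^2 - 1 = t'^2$ and $b^2 - 2\lambda b \geq -\lambda^2$. This gives
\[
\Gamma_e(\lambda) + \Delta \geq 2\lambda t' - \bigl(\tfrac32 + \eps + 2\rho\bigr)\lambda^2 + \tfrac34 t'^2 + 2\sigma - (\sigma + \eta)(1 + 2\rho - 2\eps).
\]
Choose $\lambda = \frac23 t'$, which is allowed because $t < 3/2$. The first three terms on the right then sum to $(\frac{17}{12} - \frac49 \eps - \frac89 \rho)\, t'^2$. The bracket is positive and $t'^2 \geq 2\eta$, so this is at least $(\frac{17}{6} - \eps - 2\rho)\eta$. Hence
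\begin{align*}
\Gamma^*_e + \Delta &\geq \eta \bigl(\tfrac{11}{6} + \eps - 4\rho\bigr) + \sigma(1 - 2\rho + 2\eps) \\
&\geq \eta \bigl(\tfrac{11}{6} - 4R - 4\eta\bigr) + \sigma(1 - 2\rho - 4\eta) && \text{as } \rho = R + \sigma + \eta \\
&\geq \eta \bigl(\tfrac32 - 4R\bigr) && \text{as } \rho \leq \tfrac13 \text{ and } 4\eta \leq \tfrac13.
\end{align*}
Finally $\frac32 - 4R \geq \frac32 \Lambda$, which proves \eqref{eq:goal}.
\end{proof}

\paragraph{Putting them together.} Choose each $\lambda(e)$ to attain $\Gamma^*_e$. Multiply \eqref{eq:save} by $u(e)$, sum over $C$, and apply \eqref{eq:cap} at $v$. We get
\[
\sum_{e \in C} u(e) \Gamma^*_e \geq \frac32 \Lambda p - \frac12 \Bigl( \frac32 \Lambda + \Delta \Bigr) = \frac32 \Lambda \eps - \frac{\Delta}{2} = \Delta.
\]
By Proposition~\ref{shift-prop}, the shift costs at most $3/4$ and so is affordable. This proves Theorem~\ref{key-thm}. \qed

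\paragraph{Proof of Theorem~\ref{main-thm}.} We use induction on $|E|$, the case $E = \emptyset$ being trivial. Deleting edges and restricting $x$ can only increase the slack of the remaining edges. In particular, we may assume that all weights are positive.

Suppose first that $H$ has no singleton edge. Set $t(e) = \sqrt{|e| w(e)}$ and $u(e) = x(e) \sqrt{w(e)/|e|}$. This is a state in which $e$ has value $\gamma(e) w(e)$ and $t(e) u(e) = w(e) x(e)$. By Cauchy--Schwarz,
\[
u(v)^2 \leq x(v) \sum_{e \in N(v)} \frac{w(e) x(e)}{|e|},
\]
and so
\[
\Psi \geq \sum_{e \in E} w(e) x(e) \Bigl( 2 - \frac{1}{|e|} \sum_{v \in e} x(v) \Bigr) = \sum_{e \in E} \bigl(1 + s(e)\bigr) w(e) x(e).
\]
Theorem~\ref{key-thm} and Proposition~\ref{round-prop} now give \eqref{eq:main}.

Next, suppose that $f = \{v\}$ is an edge. Write $W(e) = \gamma(e) w(e)$ and $q(e) = (1 + s(e)) x(e)/\gamma(e)$, so that our goal is $W(M) \geq \sum_e q(e) W(e)$. Every $k$-edge $e$ through $v$ has
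\[
1 + s(e) \leq 2 - x(v)/k \leq \gamma(e) \bigl(2 - x(v)\bigr).
\]
Indeed, the last inequality is linear in $x(v)$, is clear at $x(v) = 0$, and reduces to $(k-1)(k-2) \geq 0$ at $x(v) = 1$. It follows that $q(v) \leq x(v)(2 - x(v)) \leq 1$.

Subtract $W(f)$ from $W(e)$ for all $e \in N(v)$, and delete the edges whose weight is no longer positive. These include $f$. Let $W'$ be the new weights. By induction, the remaining hypergraph has a matching $M'$ with
\[
W'(M') \geq \sum_{e \in E} q(e) W(e) - q(v) W(f) \geq \sum_{e \in E} q(e) W(e) - W(f).
\]
Let $M = M'$ if $M'$ covers $v$, and $M = M' \cup \{f\}$ otherwise. In both cases $W(M) = W'(M') + W(f)$, as required. \qed

\section{Proof of Theorem~\ref{cex-thm}}
\label{cexsec}
The projective planes of orders $41$ and $83$ have $1723$ and $6973$ lines, of sizes $42$ and $84$ respectively. Let $n = 1723 \cdot 6973 \cdot 84^{10}$. We form the following vertex-disjoint hypergraphs, each with exactly $n$ edges.
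\begin{itemize}
\item $H_0$ is a disjoint union of copies of the grid hypergraph, whose vertices are the axis-parallel lines of $\{1, \dots, 84\}^{10}$, with one edge for the ten lines through each point. It is $10$-uniform and $84$-regular, and two of its edges share at most one vertex.
\item Each of $H_1, \dots, H_{41}$ is a disjoint union of planes of order $41$.
\item $H_{42}$ is a disjoint union of planes of order $83$.
\end{itemize}
Take new vertices $z_1, \dots, z_n$, and add $z_j$ to the $j$th edge of every $H_i$. The union $H$ has edges of sizes $11$, $43$ and $85$. Let $x = 1/42$ on the $43$-edges and $x = 1/84$ on the others.

Every vertex $v$ has $x(v) = 1$, and these equations determine $x$. To see this, note that the incidence matrix of a projective plane is non-singular, so the points of the planes determine $x$ on the $43$-edges and $85$-edges. The vertex $z_j$ then determines $x$ on the $j$th $11$-edge. Hence $x$ is basic. It is also the unique optimal fractional matching for the weights $w(e) = |e|$.

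The ratio $x(f)/\gamma(f)$ equals $11/9324$, $43/75894$ and $85/599844$ for $|f| = 11$, $43$ and $85$. Counting the edges of each size in $N[e]$ gives the following table.
\begin{center}
\begin{tabular}{|c||c|c|c||c|}
\hline
$|e|$ & $11$-edges & $43$-edges & $85$-edges & $\sum_{f \in N[e]} x(f)/\gamma(f)$ \\
\hline\hline
11 & 831 & 41 & 1 & $1.0037\ldots$ \\ \hline
43 & 1 & 1763 & 1 & $1.0002\ldots$ \\ \hline
85 & 1 & 41 & 6973 & $1.0125\ldots$ \\ \hline
\end{tabular}
\end{center}
All three sums exceed $1$, so no edge satisfies the inequality of Conjecture~\ref{bh-conj}. \qed

\appendix

\section{Proof of Corollary~\ref{main-cor}}
\label{app}
\paragraph{Part 1.} The removal of singleton edges only subtracts values of $W$ from one another, and takes polynomial time. It remains to run \textsc{Round} with finite precision.

Scale $w$ to be integral. Both sides of \eqref{eq:main}, for any matching $M$, are then multiples of $1/Q$ for an integer $Q$ of polynomial bit length that we can compute in advance. Let $\zeta = 1/(2Q|E|)$. By Proposition~\ref{round-prop}, it suffices to find at each step a move whose cost exceeds its reward by at most $\zeta$. The total error is then less than $1/Q$, and so \eqref{eq:main} holds exactly.

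We store a state through the numbers $T(e) = t(e)^2$ and $x(e) = |e| u(e)/t(e)$. In these terms,
\[
\Psi = 2 \sum_{e \in E} \frac{x(e) T(e)}{|e|} - \sum_{v \in V} \Bigl( \sum_{e \in N(v)} \frac{x(e) \sqrt{T(e)}}{|e|} \Bigr)^2.
\]
When $f$ is shifted to $v$, each surviving edge $e \in N(v)$ has $T(e)$ replaced by $T(e) - T(f)$, and $x(e)$ replaced by an arbitrary $x'(e) \in [0, x(e)]$. So the numbers $T(e)$ remain integers and never increase.

For fixed $f$ and $v$, the cheapest shift maximizes a concave quadratic function of $x'$ over a box. We replace the square roots by rational approximations with error at most $2^{-\ell}$, which preserves concavity. The resulting convex quadratic program can be solved exactly in polynomial time \cite{ktk}. We then round its solution down to multiples of $2^{-\ell}$, which keeps it feasible and bounds its bit length. These approximations change the potential by at most $2^{-\ell}$ times a polynomial in $|V|$, $|E|$ and $\max_e T(e)$.

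We do this for all pairs $(f,v)$, also evaluate the taking of each edge, and choose the move with the smallest computed excess of cost over reward. By Theorem~\ref{key-thm}, a polynomially large $\ell$ ensures that its true excess is at most $\zeta$.

\paragraph{Part 2.} Let $q(e) = (1 + s(e)) x(e)/\gamma(e)$. Given any $W: E \rightarrow \mathbb R$, apply Theorem~\ref{main-thm} with $w(e) = \max\{W(e), 0\}/\gamma(e)$ and discard the edges with $W(e) \leq 0$. This gives a matching with $W(M) \geq \sum_e q(e) W(e)$. Thus no hyperplane separates $q$ from the convex hull of the matchings, and the required distribution exists.

To compute it, we use the following extension of a theorem of Carr and Vempala, proved in \cite[Appendix A]{anegg}. Let $\mathcal S \subseteq 2^E$ and let $q: E \rightarrow [0,1]$ be rational. Suppose that an algorithm finds, for every $W$, a set $M \in \mathcal S$ with $W(M) \geq \sum_e q(e) W(e)$. Then polynomially many calls to it, and polynomial additional time, produce a distribution on $\mathcal S$ with $\Pr(e \in M) \geq q(e)$ for all $e$. Part 1 supplies such an algorithm when $\mathcal S$ is the family of matchings. \qed

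\begin{thebibliography}{99}

\bibitem{anegg} G.~Anegg, H.~Angelidakis and R.~Zenklusen. Simpler and stronger approaches for non-uniform hypergraph matching and the F\"{u}redi, Kahn, and Seymour conjecture. In \emph{Symposium on Simplicity in Algorithms (SOSA)}, 2021. arXiv:2009.00697.

\bibitem{bh} N.~Bansal and D.~G. Harris. Some remarks on hypergraph matching and the F\"{u}redi-Kahn-Seymour conjecture. arXiv:2011.07097, 2020.

\bibitem{BY04} R.~Bar-Yehuda, K.~Bendel, A.~Freund and D.~Rawitz. Local ratio: a unified framework for approximation algorithms. \emph{ACM Computing Surveys} 36, 2004.

\bibitem{brubach} B.~Brubach, K.~A. Sankararaman, A.~Srinivasan and P.~Xu. Algorithms to approximate column-sparse packing problems. \emph{ACM Transactions on Algorithms} 16, 2020.

\bibitem{chan} Y.~H. Chan and L.~C. Lau. On linear and semidefinite programming relaxations for hypergraph matching. \emph{Mathematical Programming} 135, 2012.

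\bibitem{fks} Z.~F\"{u}redi, J.~Kahn and P.~D. Seymour. On the fractional matching polytope of a hypergraph. \emph{Combinatorica} 13, 1993.

\bibitem{ghpr} L.~E. Gibbons, D.~W. Hearn, P.~M. Pardalos and M.~V. Ramana. Continuous characterizations of the maximum clique problem. \emph{Mathematics of Operations Research} 22, 1997.

\bibitem{ktk} M.~K. Kozlov, S.~P. Tarasov and L.~G. Khachiyan. The polynomial solvability of convex quadratic programming. \emph{USSR Computational Mathematics and Mathematical Physics} 20, 1980.

\bibitem{ms} T.~S. Motzkin and E.~G. Straus. Maxima for graphs and a new proof of a theorem of Tur\'{a}n. \emph{Canadian Journal of Mathematics} 17, 1965.

\bibitem{shearer} J.~B. Shearer. A note on the independence number of triangle-free graphs, II. \emph{Journal of Combinatorial Theory, Series B} 53, 1991.

\bibitem{almost} \emph{Almost tight bound for weighted $k$-set packing.} arXiv:2612.06893, 2026.

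\bibitem{settling} \emph{Settling the approximability of $k$-set packing, $k$-dimensional matching, and $k$-matroid intersection.} arXiv:2612.07662, 2026.

\end{thebibliography}

\end{document}
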